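\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[Sharp local asymmetry estimates]{Sharp local asymmetry estimates\\ for Laplace eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Laplace eigenfunction with eigenvalue $\lambda$ on a smooth closed surface is positive on at least a fraction $(1-o(1))/\log\lambda$ of every geodesic disc centered on its nodal set. This closes the gap left by Nazarov, Polterovich and Sodin, and the constant $1$ is optimal on the round sphere.

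On real analytic manifolds of dimension $n$ we obtain the lower bound $c(\log\lambda)^{1-n}$, whose order is optimal for every $n$. Both results follow from local estimates which are uniform in the equation. The proofs use a blow-up at high frequency, Liouville type theorems and, in the plane, a quasiconformal hodograph map.
\end{abstract}
\maketitle

\section{Introduction}
A solution of an elliptic equation takes both signs near each of its zeros, but the two signs may occupy very different volumes. The \emph{local asymmetry problem} asks how large this imbalance can be for eigenfunctions
\begin{equation}\label{eig}
\Delta_g\varphi+\lambda\varphi=0,\qquad \varphi\not\equiv0,
\end{equation}
of a closed connected Riemannian manifold $(M,g)$ of dimension $n$. We measure it by
$$
\alpha_M(\lambda):=\inf\left\{\frac{|\{\varphi>0\}\cap B(x,r)|}{|B(x,r)|}\ :\ \varphi\text{ is real and solves \eqref{eig}},\ \varphi(x)\geq0,\ r>0\right\},
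$$
where $\lambda$ is an eigenvalue and $|\cdot|$ denotes volume.

Donnelly and Fefferman \cite{DF2} bounded $\alpha_M(\lambda)$ from below by a negative power of $\lambda$. The exponent was improved in \cite{CM} and then by Mangoubi \cite{Man}, who reached $c\lambda^{-(n-1)/2}$. On surfaces the right scale is logarithmic. Nazarov, Polterovich and Sodin \cite{NPS} proved that
\begin{equation}\label{nps}
\alpha_M(\lambda)\geq\frac{c}{\log\lambda\,\sqrt{\log\log\lambda}}\qquad\text{if }n=2,
\end{equation}
and found spherical harmonics showing that $\alpha_{\mathbb S^2}(\lambda)\leq C/\log\lambda$ along a sequence. For planar harmonic functions they obtained the sharp order. The double logarithm enters \eqref{nps} through the area distortion of the quasiconformal map which relates an eigenfunction to a harmonic function, and they left open whether it is needed.

More recently, Wang \cite{Wang} obtained sharp lower bounds for the positivity sets of harmonic functions in $\R^n$. For eigenfunctions, we know of no improvement of \eqref{nps}, and of no logarithmic bound on general analytic manifolds of dimension $n\geq3$.

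In this paper we settle the problem on smooth surfaces, including the constant, and we determine the optimal order on analytic manifolds of every dimension.

\subsection{The sharp estimate on surfaces}
Our first result removes the double logarithm.

\begin{Theorem}[Sharp local asymmetry on smooth surfaces]\label{t:surf}
Let $(M,g)$ be a smooth closed surface. Then
$$
\liminf_{\lambda\to\infty}\ \alpha_M(\lambda)\log\lambda\geq1.
$$
\end{Theorem}

The formulation in \cite{NPS} concerns discs whose concentric half meets $\{\varphi>0\}$. Such a disc contains a disc of half the radius centered in $\{\varphi>0\}$, so Theorem \ref{t:surf} gives the bound $c/\log\lambda$ there too.

\subsection{Analytic metrics in any dimension}
In higher dimensions we need analyticity. We do not know what happens for metrics which are only smooth when $n\geq3$.

\begin{Theorem}[Local asymmetry on analytic manifolds]\label{t:anal}
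Let $(M,g)$ be a closed real analytic Riemannian manifold of dimension $n\geq2$. There is $c>0$ such that $\alpha_M(\lambda)\geq c(\log\lambda)^{1-n}$ for all large eigenvalues $\lambda$.
\end{Theorem}

Neither statement can be improved.

\begin{Theorem}[Optimality on round spheres]\label{t:opt}
As $\lambda\to\infty$ along the whole spectrum,
$$
\alpha_{\mathbb S^2}(\lambda)=\frac{1+o(1)}{\log\lambda},\qquad\text{and}\qquad \alpha_{\mathbb S^n}(\lambda)\asymp(\log\lambda)^{1-n}\quad\text{for }n\geq3.
$$
\end{Theorem}

\subsection{Uniform local estimates}
The lower bounds come from estimates in the unit ball $B_1\subset\R^n$, which hold uniformly in two classes of solutions. Fix $K\geq1$.

The class $\mathcal S_K$ consists of the real solutions $u\not\equiv0$, with $u(0)\geq0$, of
$$
\Delta u+Vu=0\quad\text{in }B_1\subset\R^2,\qquad V\text{ real and measurable},\quad|V|\leq K.
$$
The class $\mathcal A_K$ consists of the real solutions $u\not\equiv0$, with $u(0)\geq0$, of
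$$
Lu=\sum_{i,j}a_{ij}\partial_{ij}u+b\cdot\nabla u+cu=0\quad\text{in }B_1\subset\R^n.
$$
Here the coefficients are real on $B_1$, the matrix $(a_{ij})\geq K^{-1}\mathbb I$ is symmetric there, and $(a_{ij})$, $b$, $c$ extend holomorphically to $\{z\in\C^n:|z|<2\}$ with norms at most $K$. We put
$$
\fm(u):=|\{u>0\}\cap B_1|,\qquad \beta(u):=\log\frac{\sup_{B_1}|u|}{\sup_{B_{1/2}}|u|}.
$$

\begin{Theorem}[Uniform-in-$\mathcal S_K$ estimate with the sharp constant]\label{t:loc2}
For every $\eps>0$ there is $\fm_0=\fm_0(K,\eps)>0$ such that every $u\in\mathcal S_K$ with $\fm(u)\leq\fm_0$ satisfies
$$
\fm(u)\,\log\beta(u)\geq\frac\pi2-\eps.
$$
\end{Theorem}

\begin{Theorem}[Uniform-in-$\mathcal A_K$ estimate]\label{t:locn}
There is $c=c(n,K)>0$ such that every $u\in\mathcal A_K$ satisfies $\fm(u)\geq c\,\big(\log(3+\beta(u))\big)^{1-n}$.
\end{Theorem}

For $L=\Delta$, Theorem \ref{t:locn} belongs to the work of \cite{NPS} and \cite{Wang}; we use neither estimate. As far as we know, the constant $\pi/2$ is new even for harmonic functions.

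\subsection{Liouville type theorem}
Our argument resembles the scheme used by Terracini, Tortone and Vita \cite{TTV} for uniform Schauder estimates on nodal domains. A quotient of two solutions satisfies a weighted equation in divergence form, and together with its conjugate it defines a hodograph map. The uniform estimate is then proved by a blow-up, whose limit is excluded by a Liouville theorem. Dividing by a \emph{positive} solution and passing to a Beltrami equation is already the method of \cite{NPS}. The difference here is that the hodograph map is built only after the blow-up, where it tends to the identity, so no area is lost.

Our blow-ups have unbounded frequency. The object that converges is therefore a normalized logarithm $\Psi$, and the solutions are positive on exactly half of the set $\{\nabla\Psi\neq0\}$. The limit is excluded by the following version of Carleman's inequality \cite{Car}, in which the support of the gradient replaces the support of the function. We write
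$$
H_t:=\{x\in\R^n:x_1<t\},\qquad\Sigma:=\{x\in\R^n:0<x_1<1\}.
$$

\begin{Theorem}[Liouville type theorem for thin gradients]\label{t:liou}
Let $n=2$, $0<\eta<1/10$ and $a>0$. Let $\Psi$ be subharmonic in $H_1$, with $\Psi\leq0$ in $H_0$ and $\Psi(t,0)\geq1$ for some $t\in[0,\eta]$. If $|\{\nabla\Psi\neq0\}\cap\Sigma|\leq2a$, then
$$
\Big(\sup_{H_1}\Psi\Big)^2\geq\frac{\pi\eta^2}{64a}\exp\left(\frac{\pi(1-4\eta)^2}{a}\right).
$$
\end{Theorem}

\subsection{Structure of the paper}
In Section \ref{s:2} we reduce both local estimates to a growth condition on thin annuli, and we verify it in the plane, proving Theorem \ref{t:loc2}. Section \ref{s:3} verifies it for analytic operators and proves Theorem \ref{t:locn}. Section \ref{s:4} treats eigenfunctions and contains the examples. The proof of Theorem \ref{t:liou} is given in Section \ref{s:5}.

\section{Uniform-in-$\mathcal S_K$ estimates in two dimensions}\label{s:2}
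Up to the end of Subsection \ref{ss:blow}, $\mathcal F$ denotes either $\mathcal S_K$ or $\mathcal A_K$. For $u\in\mathcal F$ we set
$$
m(r):=\log\max_{\overline B_r}|u|,\qquad \mu(r,s):=|\{u>0\}\cap(B_s\setminus B_r)|.
$$
By unique continuation $m(r)$ is finite for $0<r<1$, and by the strong maximum principle $\fm(u)>0$.

\subsection{Subharmonic functions and the three balls inequality}
We use the following compactness theorem \cite[Theorems 3.2.12 and 3.2.13]{Hor}. Let $v_k$ be subharmonic in a domain $\Omega$, or in open sets exhausting it. Suppose that they are locally uniformly bounded above, and that $v_k(z_k)\geq-C$ along a sequence converging in $\Omega$. Then a subsequence converges in $W^{1,1}_\loc$ to a subharmonic function $v$, which is plurisubharmonic if the $v_k$ are. Moreover
\begin{equation}\label{hartogs}
\limsup_k\,\sup_{Y}(v_k-\psi)\leq\sup_Y(v-\psi)\qquad\text{for $Y\subset\Omega$ compact and $\psi$ continuous}.
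\end{equation}
We record three consequences.
\begin{itemize}
\item[(S1)] If $z_k\to z$, then $\limsup v_k(z_k)\leq v(z)$.
\item[(S2)] For every small ball $B$ centered at $z$, $\liminf\sup_Bv_k\geq v(z)$.
\item[(S3)] If $v-\psi$ has a finite strict local maximum at $z$, then $v_k-\psi$ has finite local maxima at points $z_k\to z$.
\end{itemize}
Indeed, (S1) follows from \eqref{hartogs} and upper semicontinuity, (S2) from the convergence of the means on $B$, and (S3) from \eqref{hartogs} and (S2).

We also use the three balls inequality (see \cite{GL,ARRV}). There are $C\geq1$ and $\vartheta\in(0,1)$, depending on $n$ and $K$, such that for $u\in\mathcal F$ and $B_{4\rho}(x)\subset B_1$
\begin{equation}\label{three}
\sup_{B_{2\rho}(x)}|u|\leq C\Big(\sup_{B_\rho(x)}|u|\Big)^{\vartheta}\Big(\sup_{B_{4\rho}(x)}|u|\Big)^{1-\vartheta}.
\end{equation}

\begin{Lemma}\label{l:convex}
For $0<\eta<1/10$ there are $\gamma\in(0,1)$ and $C'$, depending only on $n,K,\eta$, such that for $u\in\mathcal F$, $0<h\leq r$ and $r+2h<1$,
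$$
m(r+h+\eta^2h)-m(r+h)\geq\gamma\big(m(r+h)-m(r)\big)-C'.
$$
\end{Lemma}
\begin{proof}
Write $m_0,m_1,m_2$ for the values of $m$ at $r$, $r+h$, $r+h+\eta^2h$. We may assume that $m_1>m_0$, so that $m_1$ is attained at a point $x^*$ with $|x^*|>r$. Let $\rho=\eta^2h/4$ and $\ell=\lceil4/\eta^2\rceil+1$. Take equally spaced points $x_0,\dots,x_\ell$ on the radius from $x_0=(r-\rho)x^*/|x^*|$ to $x_\ell=x^*$; consecutive ones are at distance at most $\rho$.

By \eqref{three}, the numbers $s_i=\log\sup_{B_\rho(x_i)}|u|-m_2$ satisfy $s_{i+1}\leq\log C+\vartheta s_i$. Hence, with $\gamma=\vartheta^\ell$,
$$
m_1-m_2\leq s_\ell\leq C'+\gamma(m_0-m_2)\leq C'+\gamma(m_0-m_1).\qedhere
$$
\end{proof}

\subsection{The iteration over annuli}
\begin{Definition}
Let $0<\eta<1/10$, $a>0$ and $Q\geq1$. The class $\mathcal F$ satisfies the \emph{growth condition} $G(\eta,a,Q)$ if there are $\delta\in(0,1/4]$ and $\nu_*\geq1$ with the following property. If $u\in\mathcal F$, $0<h\leq\delta r$, $r+h<1$, and
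$$
\mu(r,r+h)\leq ah^n,\qquad m(r+\eta h)-m(r)\geq\nu_*,
$$
then $m(r+h)-m(r)\geq Q\big(m(r+\eta h)-m(r)\big)$.
\end{Definition}

\begin{Proposition}\label{p:iter}
Assume $G(\eta,a,Q)$ and $\Gamma:=\gamma Q/2>1$, where $\gamma$ is given by Lemma \ref{l:convex}. Then there is $\fm_0>0$ such that every $u\in\mathcal F$ with $\fm(u)\leq\fm_0$ satisfies
$$
\log\beta(u)\geq(1-4\eta)^{\frac n{n-1}}\left(\frac a{\fm(u)}\right)^{\frac1{n-1}}\log\Gamma.
$$
\end{Proposition}
\begin{proof}
Enlarge $\nu_*$ so that $\nu_*\geq2C'/\gamma$, and put $r_0=\eta$, $h_0=\delta\eta$. We shall take $\fm_0\leq ah_0^n$.

\smallskip
Step 1: the first increment is large. We claim that $m(r_0+\eta h_0)-m(r_0)\geq\nu_*$ if $\fm_0$ is small. Otherwise there are $u_k\in\mathcal F$ with $\fm(u_k)\to0$ which, after normalization, satisfy $|u_k|\leq1$ in $B_{r_0+\eta h_0}$ and $\sup_{B_{r_0}}|u_k|\geq e^{-\nu_*}$. By interior estimates a subsequence converges locally in $C^1$ to a nonzero solution $u$ of an elliptic equation with bounded coefficients. We have $u\leq0$ and $u(0)=0$, against the strong maximum principle.

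\smallskip
Step 2: choice of the annuli. For $j\geq1$ let $r_j=r_{j-1}+h_{j-1}$, and let $h_j$ be the smallest $h\geq\eta h_{j-1}$ such that $\mu(r_j,r_j+h)\leq ah^n$. The value $h=h_0$ is always admissible, so $h_j\leq h_0$. By continuity, either $h_j=\eta h_{j-1}$ or $\mu_j:=\mu(r_j,r_j+h_j)$ equals $ah_j^n$. Thus
\begin{equation}\label{hj}
h_j\leq\eta h_{j-1}+(\mu_j/a)^{1/n}.
\end{equation}
Set $\nu_j=m(r_j+\eta h_j)-m(r_j)$. If $r_j\leq1-\eta$ and $\nu_j\geq\nu_*$, the growth condition gives $m(r_{j+1})-m(r_j)\geq Q\nu_j$. Since $\eta h_{j+1}\geq\eta^2h_j$, Lemma \ref{l:convex} then gives $\nu_{j+1}\geq\Gamma\nu_j$.

As $m$ is bounded on $[\eta,1-\eta/2]$, there is a first index $J$ with $r_J>1-\eta$. We stop there. Since $1/2<r_J<r_J+\eta h_J<1$, we have
$$
\beta(u)\geq\nu_J\geq\Gamma^J.
$$

Step 3: counting the annuli. They are disjoint, and $\sum_{j<J}h_j\geq1-2\eta$. Summing \eqref{hj} and using H\"older's inequality, we get
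$$
(1-\eta)(1-2\eta)\leq h_0+J^{1-\frac1n}\big(\fm(u)/a\big)^{\frac1n}.
$$
Since $h_0\leq\eta/4$, it follows that $J^{n-1}\geq(1-4\eta)^na/\fm(u)$.
\end{proof}

\subsection{The blow-up sequence}\label{ss:blow}
Suppose that $G(\eta,a_k,Q)$ fails for every $k$. Then there are $u_k\in\mathcal F$ and radii $r_k,h_k$, with $h_k\leq r_k/k$, such that
$$
\mu(r_k,r_k+h_k)\leq a_kh_k^n,\qquad\nu_k:=m(r_k+\eta h_k)-m(r_k)\geq k,\qquad m(r_k+h_k)-m(r_k)<Q\nu_k,
$$
where $m$ and $\mu$ refer to $u_k$. After a rotation, $m(r_k+\eta h_k)$ is attained at $(r_k+t_kh_k)e_1$, with $t_k\in(0,\eta]$. We may assume that $t_k\to t\in[0,\eta]$. Define
$$
U_k(x):=e^{-m(r_k)}u_k(r_ke_1+h_kx).
$$
Since $h_k/r_k\to0$, the rescaled balls $B_{r_k}$ and $B_{r_k+h_k}$ exhaust $H_0$ and $H_1$. So for every compact set $Y$ and all large $k$,
\begin{equation}\label{blow}
\begin{aligned}
&|U_k|\leq1\ \text{ on }Y\subset H_0,&&\qquad |U_k|\leq e^{Q\nu_k}\ \text{ on }Y\subset H_1,\\
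&|U_k(t_ke_1)|=e^{\nu_k},&&\qquad |\{U_k>0\}\cap Y|\leq a_k\ \text{ for }Y\subset\Sigma.
\end{aligned}
\end{equation}

\subsection{The ratio and the hodograph map}
We identify $\R^2$ with $\C$.

\begin{Proposition}\label{p:G2}
Let $0<\eta<1/10$ and $0<a\leq1/25$, and suppose that $Q:=\eta\exp\big(\frac{\pi(1-4\eta)^2}{2a}\big)\geq1$. Then $\mathcal S_K$ satisfies $G(\eta,a,Q)$.
\end{Proposition}
\begin{proof}
Otherwise we have \eqref{blow} with $a_k=a$. Moreover $\Delta U_k+V_kU_k=0$, where $|V_k|\leq\eps_k:=Kh_k^2\to0$.

\smallskip
Step 1: the ratio. Extend $V_k$ by zero and let $R_k=\eps_k^{-1/4}$. The Green operator of $B_{R_k}$ has norm $R_k^2/4$ on $L^\infty$. A Neumann series therefore produces a solution $\phi_k$ of $\Delta\phi_k+V_k\phi_k=0$ in $B_{R_k}$ with $|\phi_k-1|\leq\eps_k^{1/2}/3$. Let $D_k$ be the intersection of $B_{R_k}$ with the rescaled disc $B_{r_k+h_k}$. In this convex set the ratio $w_k=U_k/\phi_k$ has the same sign as $U_k$ and solves
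$$
\mathrm{div}(\phi_k^2\nabla w_k)=0.
$$
Define its conjugate by $\nabla\tilde w_k=\phi_k^2(-\partial_2w_k,\partial_1w_k)$ and $\tilde w_k(-1)=0$. The hodograph map $\Theta_k=w_k+i\tilde w_k$ satisfies
$$
\bar\partial\Theta_k=q_k\,\partial\Theta_k,\qquad|q_k|\leq\frac{|1-\phi_k^2|}{1+\phi_k^2}\leq\eps_k^{1/2}.
$$

Step 2: the change of variables. Extend $q_k$ by zero, and let $\chi_k$ be the principal solution of $\bar\partial\chi_k=q_k\partial\chi_k$ \cite[Theorem 5.3.2]{AIM}. Thus $\chi_k(z)-z$ is the Cauchy transform of $\omega_k=(I-q_kS)^{-1}q_k$, and $\partial\chi_k=1+S\omega_k$, where $S$ is the Beurling transform. The function $\omega_k$ is supported in $\overline B_{R_k}$, and $\|\omega_k\|_{L^p}\leq C\eps_k^{1/2}R_k^{2/p}$ for $p=2,4$. Hence
$$
\sup_{\C}|\chi_k(z)-z|+\|D\chi_k-\mathbb I\|_{L^2(\C)}\leq C\eps_k^{1/2}R_k\to0.
$$
In particular the Jacobians of $\chi_k$ tend to $1$ in $L^1_\loc$.

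By Stoilow's factorization \cite[Theorem 5.5.1]{AIM}, $\Theta_k=F_k\circ\chi_k$ with $F_k$ holomorphic in $\chi_k(D_k)$. These domains contain any compact subset of $H_1$ for large $k$. The bounds \eqref{blow} control $\re F_k$. Since $\im F_k(\chi_k(-1))=0$, gradient estimates for harmonic functions then control $F_k$. We obtain
$$
|F_k|\leq C_Y\ \text{ on }Y\subset H_0,\qquad|F_k|\leq C_Ye^{Q\nu_k}\ \text{ on }Y\subset H_1,\qquad|F_k(\chi_k(t_k))|\geq\tfrac12e^{\nu_k},
$$
and
\begin{equation}\label{areaF}
\limsup_k|\{\re F_k>0\}\cap Y|\leq a\qquad\text{for compact }Y\subset\Sigma.
\end{equation}
Along a subsequence, $\Psi_k=\nu_k^{-1}\log|F_k|$ converges in $W^{1,1}_\loc(H_1)$ to a subharmonic function $\Psi$. It satisfies $\Psi\leq Q$ in $H_1$, $\Psi\leq0$ in $H_0$ and, by (S1), $\Psi(t)\geq1$.

\smallskip
Step 3: equidistribution of the sign. Let $b(\theta)=\mathbf 1_{\{\cos\theta>0\}}-\frac12$. This function has mean zero, so it has a periodic Lipschitz primitive $\mathsf B$. The function $\mathsf B(\arg F_k)$ is single valued and bounded. It is locally Lipschitz away from the isolated zeros of $F_k$, and its gradient is locally integrable, so it belongs to $W^{1,1}_\loc$. By the Cauchy--Riemann equations,
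$$
b(\arg F_k)\,(-\partial_2\Psi_k,\partial_1\Psi_k)=\nu_k^{-1}\nabla\big(\mathsf B(\arg F_k)\big).
$$
The right hand side tends to zero in the sense of distributions, while $\nabla\Psi_k\to\nabla\Psi$ strongly in $L^1_\loc$. Hence every weak-$*$ limit of $b(\arg F_k)$ vanishes almost everywhere on $\{\nabla\Psi\neq0\}$. In other words, $\mathbf 1_{\{\re F_k>0\}}\rightharpoonup\frac12$ on this set, and \eqref{areaF} gives
$$
|\{\nabla\Psi\neq0\}\cap\Sigma|\leq2a.
$$
Theorem \ref{t:liou} now yields $Q^2\geq\frac\pi{64a}Q^2$, which is false for $a\leq1/25$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:loc2}]
Fix $\eta$. For small $a$, Propositions \ref{p:G2} and \ref{p:iter} apply and give, when $\fm(u)$ is small enough,
$$
\fm(u)\log\beta(u)\geq(1-4\eta)^2\left(\frac\pi2(1-4\eta)^2+a\log\frac{\gamma\eta}2\right).
$$
The constant $\gamma$ does not depend on $a$. So it suffices to choose first $\eta$ and then $a$ small.
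\end{proof}

\section{Uniform-in-$\mathcal A_K$ estimates in any dimension}\label{s:3}
Here the holomorphic extension of the solution takes the place of the hodograph map. We use the quantitative analyticity of solutions (see \cite{MN}, and \cite{DF1} for its use in this setting). If $Lu=0$ in a real ball $B_\rho(x)\subset B_1$, with $L$ as in the definition of $\mathcal A_K$, then $u$ extends to the complex ball $\{|z-x|<\kappa\rho\}$ and is bounded there by $C\sup_{B_\rho(x)}|u|$. The constants $\kappa,C>0$ depend only on $n$ and $K$.

\subsection{An oscillation lemma}
The next lemma is a variant of an estimate of Donnelly and Fefferman \cite[Section 5]{DF1}. We prove the form that we need. Let $\mathbb D_r=\{\tau\in\C:|\tau|<r\}$.

\begin{Lemma}\label{l:osc}
Let $v\leq M$ be plurisubharmonic in $\mathbb D_3^n$, with $v(z_0)\geq-M$ at some $z_0\in\mathbb D_1^n$. For all $s_1,\dots,s_n\in[0,1/2]$ and $\Lambda>0$,
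$$
\Big|\Big\{x\in(-1,1)^n:\ \sup_{|w_j|\leq s_j}v(x+w)>v(x)+\Lambda\sum_js_j\Big\}\Big|\leq\frac{C_nM}{\Lambda},
$$
where the supremum is taken over complex $w$.
\end{Lemma}
\begin{proof}
Step 1: one variable. Let $g\leq0$ be subharmonic in $\mathbb D_3$ and let $|\tau_0|<1$. By the Poisson--Jensen formula,
$$
g(\tau)=\int\log|\tau-\zeta|\,d\sigma(\zeta)+H(\tau)\quad\text{in }\mathbb D_2,\qquad\|\sigma\|+\|H\|_{C^1(\mathbb D_2)}\leq C|g(\tau_0)|,
$$
where $\sigma$ is a positive measure on $\mathbb D_{5/2}$. In particular
\begin{equation}\label{L1}
I:=\int_{-1}^1|g|\,dt\leq C|g(\tau_0)|.
\end{equation}
Now choose $\tau_0$ real with $|g(\tau_0)|\leq I/2$. For real $t$ and $|w|\leq s\leq1/2$ we have
$$
\log\frac{|t+w-\zeta|}{|t-\zeta|}\leq
\begin{cases}\re\dfrac w{t-\zeta}+\dfrac{s^2}{2|t-\zeta|^2}&\text{if }|t-\zeta|>2s,\\[2mm]
\log\big(3s/|t-\zeta|\big)&\text{if }|t-\zeta|\leq2s.\end{cases}
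$$
Let $\tilde\zeta$ be the point $\zeta$ moved vertically by $s$ away from the real axis. The kernels $(t-\zeta)^{-1}\mathbf 1_{\{|t-\zeta|>2s\}}$ and $(t-\tilde\zeta)^{-1}$ differ by a function of $t$ whose $L^1$ norm is at most $C$. The remaining terms above have $L^1$ norm at most $Cs$. Therefore
$$
\sup_{|w|\leq s}g(t+w)-g(t)\leq s\left|\int\frac{d\sigma(\zeta)}{t-\tilde\zeta}\right|+s\,E(t),\qquad\|E\|_{L^1(-1,1)}\leq CI.
$$
Apply Kolmogorov's weak type inequality for Cauchy transforms to the parts of the measure in the two half-planes, and Chebyshev's inequality to $E$. We find that the left hand side exceeds $\Lambda s$ on a subset of $(-1,1)$ of measure at most $CI/\Lambda$.

\smallskip
Step 2: several variables. Put $g_0=v-M$ and $g_j(z)=\sup_{|w|\leq s_j}g_{j-1}(z+we_j)$. Using \eqref{L1} in one variable after another, we get $\int_{(-1,1)^n}|g_0|\leq C_nM$. The same bound holds for every $g_j$, because $g_0\leq g_j\leq0$. The function $g_{j-1}$ is subharmonic in the $j$-th variable. By Step 1 and Fubini's theorem, $g_j-g_{j-1}>\Lambda s_j$ on a set of measure at most $C_nM/\Lambda$. It remains to sum over $j$.
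\end{proof}

\subsection{The limit profile}
Suppose that we have \eqref{blow} for $\mathcal F=\mathcal A_K$. Along a subsequence, the rescaled operators converge to $\sum A_{ij}\partial_{ij}$, where $A$ is a constant positive definite matrix. The convergence of the coefficients is locally uniform in $\C^n$.

The functions $U_k$ extend holomorphically, for large $k$, to any compact subset of a fixed connected complex neighbourhood $\mathcal O$ of $H_1$. The upper bounds in \eqref{blow} persist, up to a constant factor, near the corresponding real points. So, along a subsequence, $\Psi_k=\nu_k^{-1}\log|U_k|$ converges to a plurisubharmonic function $\Psi$ on $\mathcal O$ with
\begin{equation}\label{psin}
\Psi\leq Q\ \text{ in }\mathcal O,\qquad\Psi\leq0\ \text{ on }\overline{H_0},\qquad\Psi(te_1)\geq1.
\end{equation}
To reach $\partial H_0$ we restricted $\Psi$ to complex lines parallel to $e_1$, and used that a segment is not thin at its endpoints \cite[Theorem 3.8.3]{Ran}.

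We write $z=x+iy$, and $z\cdot z'$ for the bilinear product.

\begin{Lemma}\label{l:eik}
If $\psi$ is smooth and real, and $\Psi-\psi$ has a finite local maximum at $z_0\in\mathcal O$, then $A\nabla_x\psi\cdot\nabla_y\psi=0$ at $z_0$.
\end{Lemma}
\begin{proof}
Adding $|z-z_0|^2$ to $\psi$, we may assume that the maximum is strict. Let $z_k\to z_0$ be given by (S3), and put $\zeta=(\nabla_x\psi-i\nabla_y\psi)(z_0)$. The functions $g_k(w)=U_k(z_k+w/\nu_k)/U_k(z_k)$ satisfy $g_k(0)=1$ and
$$
|g_k(w)|\leq\exp\big(\re(\zeta\cdot w)+o(1)\big)
$$
locally uniformly in $\C^n$. By Montel's and Liouville's theorems, $g_k\to e^{\zeta\cdot w}$. Passing to the limit in the equation gives $A\zeta\cdot\zeta=0$, and we take the imaginary part.
\end{proof}

\subsection{Proof of Theorem \ref{t:locn}}
By Proposition \ref{p:iter}, applied with $\eta=1/20$ and $Q=4/\gamma$, it is enough to prove the following statement. (When $\fm(u)>\fm_0$ the theorem is trivial.)

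\begin{Proposition}
For all $0<\eta<1/10$ and $Q\geq1$ there is $a>0$ such that $\mathcal A_K$ satisfies $G(\eta,a,Q)$.
\end{Proposition}
\begin{proof}
Otherwise we have \eqref{blow} with $a_k=1/k$, and a limit $\Psi$ as in \eqref{psin}. We shall find a compact set $Y\subset\Sigma$ such that $\liminf|\{U_k>0\}\cap Y|>0$, which contradicts \eqref{blow}.

\smallskip
Step 1: a contact point with nonzero slope. Choose a smooth function $f$ with $f'>0$, $f(0)=0$, $f(\eta)\leq1/2$ and $f(1-\eta)\geq Q$. On the real slab $0\leq x_1\leq1-\eta$ consider
$$
\Psi(x)-f(x_1)-x_2^2-\dots-x_n^2.
$$
This function is upper semicontinuous, positive at $te_1$, nonpositive on the two faces, and tends to $-\infty$ at infinity. So it has a maximum at a point of $\Sigma$. We move the origin to this point. Then there are $p\in\R^n\setminus\{0\}$ and $\Lambda_0>0$ such that the plurisubharmonic function
$$
\Phi(z):=\Psi(z)-\Psi(0)-\re\big(p\cdot z+\Lambda_0\,z\cdot z\big)
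$$
vanishes at $0$ and is nonpositive at nearby real points.

The function $\Phi$ is also bounded above near $0$. Estimating the harmonic measure in half-discs of the complex lines $x+\C y$, we get $\Phi(x+iy)\leq C_1|y|$ near $0$. Hence, along a sequence $\rho\to0$, the functions $\Phi^\rho(z)=\Phi(\rho z)/\rho$ converge to a plurisubharmonic function $\Phi^0\leq C_1|y|$ on $\C^n$. By (S3) and Lemma \ref{l:eik}, for smooth real $\psi$,
\begin{equation}\label{eik0}
A(p+\nabla_x\psi)\cdot\nabla_y\psi=0\qquad\text{at every finite local maximum of }\Phi^0-\psi.
\end{equation}
The terms coming from $\Lambda_0z\cdot z$ are $O(\rho)$ and disappear in the limit.

\smallskip
Step 2: there is no growth in the direction $e=Ap/|Ap|$. Since $p\cdot e>0$, we can write $y=\tau e+y'$ with $\tau\in\R$ and $y'\perp p$. We claim that
\begin{equation}\label{flat}
\Phi^0(x+iy)\leq(C_1+1)|y'|.
\end{equation}
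For $T,\eps,\eps'>0$ consider, on the set $0\leq\tau<T$, the function
$$
\psi=\frac\eps{T-\tau}+(C_1+1)\sqrt{\eps^2+|y'|^2}+\eps'\sqrt{1+|x|^2}.
$$
We have $e\cdot\nabla_y\psi\geq\eps/T^2$, $|\nabla_y\psi|\leq C_{\eps,T}\,e\cdot\nabla_y\psi$ and $|\nabla_x\psi|\leq\eps'$. So the left hand side of \eqref{eik0} is positive everywhere when $\eps'$ is small, and $\Phi^0-\psi$ has no finite interior maximum. On the other hand, $\Phi^0-\psi$ is negative on $\{\tau=0\}$, and tends to $-\infty$ as $\tau\to T$ or $|x|+|y'|\to\infty$. Therefore $\Phi^0\leq\psi$. Letting $\eps'\to0$ and then $\eps\to0$ proves \eqref{flat} for $\tau\geq0$. The case $\tau\leq0$ is symmetric.

\smallskip
Step 3: many points have bounded doubling and a definite slope. In this step the constants $C_i$ depend only on $n,A,p,C_1$. Let $f_2,\dots,f_n$ be an orthonormal basis of $p^\perp$, let $0<\sigma<1$, and put
$$
Z(\zeta)=\rho\Big(\zeta_1e+\sigma\sum_{j\geq2}\zeta_jf_j\Big),\qquad\Phi_k(z)=\Psi_k(z)-\Psi(0)-\re(p\cdot z+\Lambda_0z\cdot z).
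$$
By \eqref{flat} and \eqref{hartogs}, we have $\Phi\circ Z\leq C_2\sigma\rho$ on the closure of $\mathbb D_3^n$ for small $\rho$ in our sequence. Fix such a $\rho$. By \eqref{hartogs} and (S2), for large $k$ the function $\Phi_k\circ Z$ satisfies the hypotheses of Lemma \ref{l:osc} with $M=2C_2\sigma\rho$.

Let $s=N/\nu_k$, where $N$ is fixed below. We apply the lemma twice, with $\Lambda=4C_nM$. The first time we take $s_1=s/\rho$ and $s_j=0$ for $j\geq2$. The second time we take all $s_j$ equal to $C_3s/(\sigma\rho)$. We obtain a set $E_k$, filling at least half of the real box $Z((-1,1)^n)$, such that for $x\in E_k$ the value $\Phi_k(x)$ is finite and
$$
\Phi_k(x-se)\leq\Phi_k(x)+C_4\sigma s,\qquad\sup_{B_{4s}(x)}\Phi_k\leq\Phi_k(x)+C_5s.
$$
We choose $\sigma$, and then $\rho$, so small that $C_4\sigma$ and the slope of $\Lambda_0|x|^2$ near the box add up to less than $p\cdot e/2$. We also require a compact neighbourhood $Y$ of the box to lie in the strip $\Sigma$. For $x\in E_k$, the function $g(w)=U_k(x+sw)/|U_k(x)|$ then satisfies
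\begin{equation}\label{good}
|g(0)|=1,\qquad|g(-e)|\leq e^{-Np\cdot e/2},\qquad|g|\leq e^{C_6N}\ \text{ in }B_4.
\end{equation}

Step 4: conclusion. By Harnack's inequality, every solution $g\leq0$ of $\sum A_{ij}\partial_{ij}g=0$ in $B_4$ satisfies $|g(-e)|\geq c_A|g(0)|$. Fix $N$ with $e^{-Np\cdot e/2}<c_A$. Then there is $c>0$ such that $|\{g>0\}\cap B_4|\geq c$ for all large $k$ and all $x\in E_k$. Otherwise a sequence of these functions would converge, locally uniformly, to a nonpositive solution of the limit equation satisfying \eqref{good}.

By Fubini's theorem,
$$
|B_{4s}|\,|\{U_k>0\}\cap Y|\geq\int_{E_k}|\{U_k>0\}\cap B_{4s}(x)|\,dx\geq c\,s^n|E_k|.
$$
Since $|E_k|$ is bounded below independently of $k$, this is the desired contradiction.
\end{proof}

\section{Eigenfunctions and optimality}\label{s:4}
We use two classical facts about solutions of \eqref{eig} on a smooth closed manifold, for large $\lambda$; see \cite{DF1}. First, every ball of radius $C_0\lambda^{-1/2}$ contains a zero of $\varphi$. Second, for every $x$ and all $r\leq r_M$,
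\begin{equation}\label{DF}
\sup_{B(x,2r)}|\varphi|\leq e^{C\sqrt\lambda}\sup_{B(x,r)}|\varphi|.
\end{equation}
We write $P=\{\varphi>0\}$.

\subsection{Proof of Theorems \ref{t:surf} and \ref{t:anal}}
Let $M$ be a smooth surface and $0<\eps\leq1/2$. Put $\ell=C_0\eps^{-1}\lambda^{-1/2}$. Let $\varphi(x)\geq0$; we may assume that $r\leq\operatorname{diam}M$.

\smallskip
Step 1: radii $r\leq\ell/\eps$. Take isothermal coordinates centered at $x$, obtained from a fixed finite atlas by a translation and a dilation, with conformal factor equal to $1$ at $x$. The disc $B(x,r)$ contains a Euclidean disc of radius $(1-o(1))r$, where $o(1)\to0$ as $\lambda\to\infty$, uniformly in $x$ and $r$.

Rescaling this disc to $B_1$, we get $u\in\mathcal S_K$ with $K=K(M,\eps)$. By \eqref{DF}, $\beta(u)\leq C\sqrt\lambda$. Theorem \ref{t:loc2} gives $\fm(u)\geq(\pi-o(1))/\log\lambda$, that is,
\begin{equation}\label{small}
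|P\cap B(x,r)|\geq\frac{1-o(1)}{\log\lambda}\,|B(x,r)|.
\end{equation}

Step 2: radii $r>\ell/\eps$. Every disc $B(y,\ell)$ contains a disc of radius $(1-\eps)\ell$ centered at a zero of $\varphi$, to which \eqref{small} applies. Moreover $|B(y,\ell)|=(1+o(1))\pi\ell^2$. By Fubini's theorem,
$$
(1+o(1))\pi\ell^2\,|P\cap B(x,r)|\geq\int_{B(x,r-\ell)}|P\cap B(y,\ell)|\,dy\geq\frac{(1-\eps)^2-o(1)}{\log\lambda}\,\pi\ell^2\,|B(x,r-\ell)|.
$$
The Bishop--Gromov inequality gives $|B(x,r-\ell)|\geq(1-C_M\eps)|B(x,r)|$. Letting $\lambda\to\infty$ and then $\eps\to0$ proves Theorem \ref{t:surf}.

\smallskip
For Theorem \ref{t:anal} take $\eps=1/2$ and a finite atlas of analytic charts. In Step 1, a coordinate ball of radius $c_Mr$ contained in $B(x,r)$ rescales to give $u\in\mathcal A_K$, with $K=K(M)$ and $\beta(u)\leq C\sqrt\lambda$. Theorem \ref{t:locn} gives \eqref{small} with $c(\log\lambda)^{1-n}$ as the factor on the right. Step 2 is unchanged up to constants, since $|B(x,r/2)|\geq c|B(x,r)|$. \qed

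\subsection{Proof of Theorem \ref{t:opt}}
Only the upper bounds remain. As in \cite{NPS}, we truncate an entire function of doubly exponential growth and transplant it to the sphere. Let $\Pi=\{\re z>0,\ |\im z|<\pi\}$. The Cauchy integral of $\exp(e^z)$ over $\partial\Pi$ defines a classical entire function $E$ (see \cite[Part III, Problem 158]{PS}) with
$$
|E|\leq C_E\ \text{ outside }\Pi,\qquad|E-\exp(e^z)|\leq C_E\ \text{ in }\Pi.
$$

Step 1: transplantation. Let $v$ be harmonic in $\R^n$, with $v(0)=0$. Suppose that $v\leq-2$ somewhere in $B_R$, and that the Taylor polynomial $\sum_{j=1}^kp_j$ of $v$ at $0$ differs from $v$ by at most $1$ in $B_R$. We claim that
\begin{equation}\label{transplant}
\alpha_{\mathbb S^n}\big(k(k+n-1)\big)\leq\frac{|\{v>-2\}\cap B_R|}{|B_R|}.
\end{equation}
Each $p_j$ is a homogeneous harmonic polynomial of degree $j$. So there is a Gegenbauer polynomial $G_j$, with $G_j(1)=1$, such that $p_j(x)G_j(x_{n+1})$ is a spherical harmonic of degree $k$ on $\mathbb S^n$. The spherical harmonic $Y_\rho=\sum_j\rho^{-j}p_jG_j$ vanishes at the north pole, and
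$$
Y_\rho\big(\rho x,\sqrt{1-\rho^2|x|^2}\big)\to\sum_jp_j(x)\qquad\text{uniformly in $B_R$, as }\rho\to0.
$$
For small $\rho$ the left hand side is not identically zero, and in $B_R$ it is positive only where $v>-2$, apart from a set whose measure tends to zero. This proves \eqref{transplant}.

\smallskip
Step 2: the case $n=2$. Choose $\xi>0$ with $\re E(\xi)=C_E+3$, and set $v(z)=\re E(\xi+z)-C_E-3$. If $v(z)>-2$, then $\xi+z$ belongs to
$$
\mathcal T=\{x+iy:\ x>0,\ |y|<\pi/2,\ \cos(e^x\sin y)>0\}.
$$
By the Riemann--Lebesgue lemma, the length of the vertical sections of $\mathcal T$ tends to $\pi/2$ as $x\to\infty$. Hence
$$
|\{v>-2\}\cap B_R|\leq(\pi/2+o(1))R.
$$
Take $R=\log k-2\log\log k$. By Cauchy's estimates on the circle of radius $R+1$, the Taylor remainder of order $k$ in $B_R$ is at most
$$
(R+1)\left(\frac R{R+1}\right)^{k}\exp(Ce^R)\to0.
$$
So \eqref{transplant} gives $\alpha_{\mathbb S^2}(k(k+1))\leq(1+o(1))/(2\log k)$, as required. Since $\log\beta(v(R\,\cdot))\leq R+O(1)$, the same function shows that the constant $\pi/2$ in Theorem \ref{t:loc2} is optimal.

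\smallskip
Step 3: the case $n\geq3$. Write $x=(x_1,x')$, and let $d\omega$ be the normalized measure on $\mathbb S^{n-2}$. The function
$$
u(x)=\re\int_{\mathbb S^{n-2}}E(x_1+i\omega\cdot x')\,d\omega=c_n|x'|^{3-n}\re\int_{-|x'|}^{|x'|}E(x_1+it)\big(|x'|^2-t^2\big)^{\frac{n-4}2}dt
$$
is harmonic. It satisfies $|u|\leq\exp(e^{|x|})+C_E$ and $u(x_1,0)=\re E(x_1)$.

We claim that $|u|\leq C_*(1+|x|)^{n+1}$ when $|x'|\geq2\pi$. This is clear if $x_1\leq0$. If $x_1>0$, the part $|t|\geq\pi$ of the integral contributes at most $C_E$. In the remaining part put $\zeta=x_1+it$. The weight $(|x'|^2+(\zeta-x_1)^2)^{(n-4)/2}$ is holomorphic for $|\im\zeta|<|x'|$. We may therefore move the segment $|t|\leq\pi$ to the other three sides of the rectangle $[0,x_1]\times[-\pi,\pi]$. There $|E|\leq C_E$ and the weight is at most $C(1+|x|)^n$, which proves the claim.

Now take $R=\frac14\log k$. For large $k$ there is $\xi\in(0,R)$ with $u(\xi e_1)=C_*(3R)^{n+1}+2$. Set $v=u(\xi e_1+\cdot)-u(\xi e_1)$. Then $\{v>-2\}\cap B_R$ lies in the tube $|x'|<2\pi$, so it fills at most a fraction $CR^{1-n}$ of $B_R$. In $B_{2R}$ we have $|v|\leq\exp(Ck^{3/4})$, so the Taylor remainder in $B_R$ is at most $C(2/3)^k\exp(Ck^{3/4})\to0$. We conclude by \eqref{transplant}. \qed

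\section{Liouville type theorem}\label{s:5}
\begin{proof}[Proof of Theorem \ref{t:liou}]
We use coordinates $(x,y)\in\R^2$. We may assume that $Q:=\sup\Psi$ is finite. Put $G=\{\nabla\Psi\neq0\}\cap\Sigma$ and $W=(\Psi-\frac12)_+$.

\smallskip
Step 1: the set $\{W>0\}\cap\{x\leq1-\eta\}$ is bounded. Otherwise $\Psi(x_j,y_j)>1/2$ for some $x_j\to\bar x\in[0,1-\eta]$ and $|y_j|\to\infty$. A subsequence of the translates $\Psi(\cdot,y_j+\cdot)$ converges in $W^{1,1}_\loc(H_1)$ to a subharmonic function $\Psi_\infty$, and $\Psi_\infty(\bar x,0)\geq1/2$ by (S1).

Since $G$ has finite measure, $\nabla\Psi_\infty=0$ almost everywhere in $\Sigma$. Moreover $\Psi_\infty\leq0$ in $H_0$, and $\Psi_\infty$ is absolutely continuous on almost every horizontal line. Hence $\Psi_\infty\leq0$ almost everywhere in $H_1$, and so everywhere. This is a contradiction.

\smallskip
Step 2: the differential inequality. The function $W$ is bounded and subharmonic, so it belongs to $W^{1,2}_\loc$. Its gradient vanishes almost everywhere outside $G$. By Step 1, for every nonnegative Lipschitz function $\psi(x)$ vanishing for $x\geq1-\eta$,
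\begin{equation}\label{test}
\int\nabla W\cdot\nabla(\psi W)\leq0.
\end{equation}
Set $\mathcal E(s)=\int_{H_s}|\nabla W|^2$, $G_s=\{y:(s,y)\in G\}$ and $\theta(s)=|G_s|$. Letting $\psi$ tend to $\mathbf 1_{\{x<s\}}$, we get for almost every $s\in(0,1-\eta)$
\begin{equation}\label{flux}
\mathcal E(s)\leq\int_{G_s}W\,\partial_xW\,dy.
\end{equation}

For almost every such $s$, the function $W(s,\cdot)$ is in $H^1(\R)$, has compact support, and its derivative vanishes outside $G_s$. We claim that
\begin{equation}\label{wirt}
\int_{G_s}W^2\,dy\leq\frac{\theta(s)^2}{\pi^2}\int_\R(\partial_yW)^2\,dy.
\end{equation}
Let $\eps>0$, $\omega=\pi/(\theta(s)+2\eps)$ and
$$
g(y)=\omega\cot\big(\omega\,(\eps+|G_s\cap(-\infty,y)|)\big).
$$
This is a bounded Lipschitz function with $g'=-(\omega^2+g^2)\mathbf 1_{G_s}$. Integrating by parts,
$$
0\leq\int_{G_s}(\partial_yW-gW)^2\,dy=\int_\R(\partial_yW)^2\,dy-\omega^2\int_{G_s}W^2\,dy,
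$$
and \eqref{wirt} follows as $\eps\to0$. Combining \eqref{flux} and \eqref{wirt},
$$
\mathcal E(s)\leq\frac{\theta(s)}\pi\|\partial_yW(s,\cdot)\|_{L^2}\|\partial_xW(s,\cdot)\|_{L^2}\leq\frac{\theta(s)}{2\pi}\,\mathcal E'(s).
$$

Step 3: the two endpoints. Since $W^2$ is subharmonic and $W(t,0)\geq1/2$, its integral over the disc of radius $\eta$ centered at $(t,0)$ is at least $\pi\eta^2/4$. This disc lies in $H_{2\eta}$. As $W=0$ in $H_0$, Poincar\'e's inequality in the variable $x$ gives $\int_{H_{2\eta}}W^2\leq2\eta^2\mathcal E(2\eta)$. Hence $\mathcal E(2\eta)\geq\pi/8$.

Next take $\psi=\chi^2$ in \eqref{test}, where $\chi(x)$ decreases linearly from $1$ to $0$ on $[1-2\eta,1-\eta]$. Since $\nabla W$ vanishes outside $G$, we obtain
$$
\mathcal E(1-2\eta)\leq4\int_GW^2|\chi'|^2\leq\frac{8aQ^2}{\eta^2}.
$$
Finally, $\int_0^1\theta\,ds\leq2a$, so the Cauchy--Schwarz inequality gives $\int_{2\eta}^{1-2\eta}\theta^{-1}ds\geq(1-4\eta)^2/(2a)$. Integrating the inequality of Step 2, we conclude that
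$$
\frac{8aQ^2}{\eta^2}\geq\mathcal E(1-2\eta)\geq\frac\pi8\exp\left(\frac{\pi(1-4\eta)^2}{a}\right).\qedhere
$$
\end{proof}

\end{document}
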